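\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\title{$O(n^{\varepsilon}\sqrt{kn})$-Bit Compression and $O(n^{1/3+\varepsilon})$-Bit Labels for the Directed Planar Graph Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\eps}{\varepsilon}
\newcommand{\tldO}{\widetilde{O}}
\newcommand{\turn}{\operatorname{turn}}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\maketitle

\begin{abstract}
In the metric compression problem we are given an unweighted $n$-vertex graph and $k$ terminal vertices, and we must write a short bit string that determines all distances between terminals. Abboud et al.\ proved that $\tldO(\sqrt{kn})$ bits\footnote{$\tldO$ hides polylogarithmic factors.} suffice for undirected planar graphs, and asked whether any of their upper bounds extends to directed planar graphs. We show that $O(n^{\eps}\sqrt{kn})$ bits suffice for directed planar graphs, for every constant $\eps>0$. The same construction shortens exact distance labels for these graphs from $O(\sqrt n\log n)$ to $O(n^{1/3+\eps})$ bits. This determines the complexity of both problems up to the factor $n^{\eps}$.
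\end{abstract}

\section{Introduction}
The {\it metric compression problem}, for an unweighted graph $G$ with $n$ vertices and $k$ terminals, asks for a short encoding of the exact distances between the terminals. In the related {\it distance labeling problem}, each vertex receives its own string, and the distance from $u$ to $v$ must be computed from the strings of $u$ and $v$ alone. Compression has two obvious solutions. The distance table takes $O(k^2\log n)$ bits, and the graph itself takes $\tldO(n)$ bits if it is planar. For general graphs, and for planar graphs with polynomial weights, the obvious solutions are essentially the best \cite{GPPR,AGMW}.

More is known for unweighted planar graphs. Gavoille, Peleg, P\'erennes and Raz encoded any $k\times k$ Boolean matrix in the terminal distances of an undirected planar graph with $O(k^3)$ vertices \cite{GPPR}. Hence labels need $\Omega(n^{1/3})$ bits, and compression needs $\Omega(\sqrt{kn})$ bits for $k\ge n^{1/3}$ (see \cite{AGMW}). They also gave labels of $O(\sqrt n\log n)$ bits by a separator argument that applies to directed graphs. For undirected graphs, Gawrychowski and Uzna\'nski removed the logarithm \cite{GU}, and Rotbart and Weimann obtained $\tldO(n^{1/3})$ bits for the vertices of a single face \cite{RW}. Abboud, Gawrychowski, Mozes and Weimann compressed undirected planar metrics to $\tldO(\sqrt{kn})$ bits \cite{AGMW}. They left the directed case open, and asked in particular whether a directed planar graph with only $O(k^2)$ vertices can encode an arbitrary $k\times k$ matrix. They also asked whether their bound can be matched by an encoding that is itself a graph.

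Directions cause two difficulties. The distances from a vertex to two adjacent vertices need not be close, so the unit-Monge property used in \cite{AGMW} is lost. Moreover, a shortest path may cross another shortest path many times, visiting it in reverse order.

Our construction resembles one that Ashida and Nakagawa used to pass the $\sqrt n$ space barrier for grid graph reachability \cite{AN}. They bundle many paths through one new vertex. False connections are prevented by numerical levels, which exist because crossing paths can exchange their tails. We bundle shortest paths in the same spirit, and the exchange argument orders their distance functions. Our main result is a weighted graph with $O(n^{\eps}\sqrt{kn})$ edges that preserves the terminal distances of a directed planar graph, together with distance labels of $O(n^{1/3+\eps})$ bits.

Several ideas are borrowed. Our new vertices are hubs in the sense of Cohen et al.\ \cite{CHKZ}, except that they lie outside the graph (see also \cite{Wang}). Lemma~\ref{lem:face} is a form of the forbidden distance patterns of \cite{LP,MWW}, and Lemma~\ref{lem:vd} is a min-plus analogue of the variation diminishing property \cite{Karlin}. The counting in Lemma~\ref{lem:cut} follows Chazelle's hierarchical cuttings \cite{Chazelle}, and Lemma~\ref{lem:floor} uses sampling in the style of Clarkson and Shor \cite{CS}. Long paths are handled by a hitting set, as in \cite{BCE}. Lemma~\ref{lem:thorup} is Thorup's decomposition \cite{Thorup}, which rests on the following theorem.

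\begin{theorem}[\cite{LT,Thorup}]\label{thm:sep}
Given an undirected planar graph with nonnegative vertex weights and a rooted spanning tree, one can find in polynomial time three tree paths from the root whose removal leaves components of at most half the total weight.
\end{theorem}

\section{Preliminaries and an Outline of the Construction}
Let $G$ be an unweighted directed planar graph with $n\ge2$ vertices, and let $d_G(u,v)$ be the distance from $u$ to $v$, possibly $\infty$. We break ties by adding positive infinitesimal amounts to the edges, so that different edge sets have different lengths. Shortest paths are then unique. Numerical distances ignore these amounts. The constants in $O(\cdot)$ may depend on fixed exponents such as $\eps$.

We use two known facts. First, given $n^{O(1)}$ subsets of a finite set, each containing at least a $1/s$ fraction of it, the greedy algorithm finds $O(s\log n)$ elements that meet them all. Second, suppose that a word over $k$ letters has no two equal adjacent letters and no alternating subsequence $abab\cdots$ longer than a fixed constant. Then its length is $O(k\log^*k)$ \cite{Sz}.

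\medskip\noindent
\underline{Sequences and Hubs}

\medskip\noindent
A {\em sequence} is an integer function on a finite ordered set of {\em positions}. Its {\em increment} at $x$ is its value at $x$ minus the preceding value, and is $0$ at the first position. Let $\turn(\varphi)$ be the number of sign changes among the nonzero increments of $\varphi$. For $k\ge1$, we have $\turn(\varphi)\ge k$ exactly when $\varphi$ has a {\em zigzag} of $k+2$ positions, that is, a subsequence that alternates strictly between valleys and peaks. We note two properties.
\begin{itemize}
\item[(T1)] If $J_1<J_2<\cdots$ are disjoint intervals and $\min_{J_i}\varphi\le\psi(i)\le\max_{J_i}\varphi$, then $\turn(\psi)\le\turn(\varphi)$. Indeed, send the peaks of a zigzag to the maxima and its valleys to the minima.
\item[(T2)] If some intervals pairwise share at most an endpoint, the turn numbers of $\varphi$ on them sum to at most $\turn(\varphi)$.
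\end{itemize}
A family of sequences is {\em tame} if $\turn(\varphi-\psi)=O(1)$ for any two members. We write $\varphi\preceq\psi$ if $\psi-\varphi$ is nondecreasing. Two sequences are thus incomparable exactly when their difference has a turn. For $c\preceq c'$, the {\em band} $[c,c']$ consists of all $\varphi$ with $c\preceq\varphi\preceq c'$. Its {\em width} is the total increase of $c'-c$. A matrix $M$ is {\em Monge} if $M(t,x)+M(t',x')\le M(t,x')+M(t',x)$ whenever $t\le t'$ and $x\le x'$.

A {\em hub} $h$ consists of two sets $U_h,V_h$ and integer functions $f$ on $U_h$ and $g$ on $V_h$. It {\em contains} the pairs of $U_h\times V_h$, and for these we put $h(u,v)=f(u)+g(v)$. Its {\em size} is $|U_h|+|V_h|$. One may picture a new vertex with incoming edges of lengths $f(u)$ and outgoing edges of lengths $g(v)$.

\medskip\noindent
\underline{Outline of the Construction}

\medskip\noindent
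We fix a threshold $D$ and proceed in three steps.
\begin{enumerate}
\item Separate $G$ by directed shortest paths. Describe the routes that meet such a path by ``gate systems'', where a gate is an interval of the path that holds all visits of a route.
\item Replace each gate system by hubs that preserve the distances below $D$, using about $\sqrt D$ hubs per vertex.
\item Meet all longer shortest paths with $\tldO(n/D)$ vertices. Take $D\approx n/k$ for compression and $D\approx n^{2/3}$ for labels.
\end{enumerate}
Steps 1 and 2 give Theorem~\ref{thm:hubs}, and step 3 gives Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:hubs}
For every constant $\eps>0$ and integer $1\le D\le n$, there is a set of hubs on the vertices of $G$, with all values of $f$ and $g$ in $[0,D]$, such that:
\begin{enumerate}
\item $h(u,v)\ge d_G(u,v)$ whenever $h$ contains $(u,v)$;
\item if $d_G(u,v)<D$, then equality holds for some hub;
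\item every vertex belongs to $O(n^{\eps}\sqrt D)$ hubs.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:main}
Let $\eps>0$ be a constant and $G$ an unweighted directed planar graph with $n$ vertices. The following can be computed in polynomial time.
\begin{itemize}
\item[(a)] For any $k$ terminals, a directed graph with $O(n^{\eps}\sqrt{kn})$ edges of lengths in $\{0,\ldots,n\}$ that contains the terminals and has the same terminal distances as $G$. It can be encoded in $O(n^{\eps}\sqrt{kn})$ bits.
\item[(b)] Labels of $O(n^{1/3+\eps})$ bits such that the labels of $u$ and $v$ determine $d_G(u,v)$.
\end{itemize}
\end{theorem}

\section{Graph Transformation}
We pass from $G$ to gate systems in Section~\ref{sec:gate}, and from gate systems to hubs in Section~\ref{sec:cover}. Planarity is used only in the first of these.

\subsection{Gate System}\label{sec:gate}

\begin{definition}
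A {\em line system} consists of finite sets $U,V$ and tame families $(a_u)_{u\in U}$ and $(b_v)_{v\in V}$ on common positions. Its {\em value} at $(u,v)$ is $\min_x(a_u(x)+b_v(x))$.
\end{definition}

Line systems describe routes that cross a separator once. The next notion allows several crossings.

\begin{definition}
A {\em gate system} has two such tame families, a partition of the positions into intervals called {\em gates}, and an integer matrix $K_J$ for each gate $J$. Its values are
\[
\delta_J(u,v)=\min_{x,z\in J}\bigl(a_u(x)+K_J(x,z)+b_v(z)\bigr),\qquad \delta=\min_J\delta_J.
\]
In addition, $O(1)$ line systems are {\em attached} to each gate $J$. Each has its own positions, is indexed by subsets of $U$ and $V$, and has value at least $\delta_J$. A pair $(u,v)$ is {\em served at $J$} if one of them has value $\delta(u,v)$ at this pair.
\end{definition}

We regard a line system as a gate system whose gates are single positions, with $K_J=0$ and with its restriction to $J$ attached to $J$. Every pair is then served. The goal of this subsection is the following lemma.

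\begin{lemma}\label{lem:trans}
There is a collection of gate systems, indexed by vertices of $G$, in which each vertex occurs $O(\log^2n)$ times. Each system has $\delta\ge\min(d_G,n)$. Every pair $u\ne v$ at finite distance is served in a system with $\delta(u,v)=d_G(u,v)$.
\end{lemma}

Its proof needs Lemmas~\ref{lem:face} to~\ref{lem:interval}.

\begin{lemma}\label{lem:face}
In a strongly connected plane digraph with nonnegative integer lengths, take as positions distinct vertices in their order around a face. Then the families $(d(u,\cdot))_u$ and $(d(\cdot,v))_v$ are tame.
\end{lemma}
\begin{proof}
Let $\varphi=d(u,\cdot)-d(u',\cdot)$. If $z$ is on a shortest path from $u$ to $x$, then $d(u,z)=d(u,x)-d(z,x)$ and $d(u',z)\ge d(u',x)-d(z,x)$. Hence $\varphi(z)\le\varphi(x)$. Likewise $\varphi(z)\ge\varphi(x)$ on a shortest path from $u'$ to $x$.

Suppose that $\varphi$ has three turns on the face. After exchanging $u$ and $u'$ if necessary, it has a zigzag with three valleys and two peaks. The two valleys next to the lower peak are strictly below both peaks, and these four positions alternate around the face. The shortest paths from $u$ to the two valleys are therefore disjoint from those from $u'$ to the two peaks, which contradicts planarity. For the second family, reverse the edges.
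\end{proof}

\begin{lemma}\label{lem:vd}
Let $M$ be Monge, and put $(Ma)(t)=\min_x(M(t,x)+a(x))$. Then $\turn(Ma-Ma')\le\turn(a-a')$.
\end{lemma}
\begin{proof}
Let $\varphi=a-a'$ and $\psi=Ma-Ma'$. Let $x(t)$ and $x'(t)$ be minimizers for $(Ma)(t)$ and $(Ma')(t)$. Then $\varphi(x(t))\le\psi(t)\le\varphi(x'(t))$. For $t<t'$, the sequence $e=M(t',\cdot)-M(t,\cdot)$ is nonincreasing, and
\[
\psi(t')-\psi(t)\le e(x(t))-e(x'(t')).
\]
So $\psi(t)<\psi(t')$ implies $x(t)<x'(t')$. Symmetrically, $\psi(t)>\psi(t')$ implies $x'(t)<x(t')$. Sending each valley $t$ to $x(t)$ and each peak $t$ to $x'(t)$ turns a zigzag of $\psi$ into a zigzag of $\varphi$.
\end{proof}

\begin{lemma}[\cite{Thorup}]\label{lem:thorup}
There is a collection of pairs $(H,P)$, where $H$ is a subgraph of $G$ and $P\subseteq H$ is a shortest path of $G$, such that each vertex lies in $H$ for $O(\log n)$ pairs. For every directed path $\pi$ of $G$, some pair has $\pi\subseteq H$ and $\pi\cap P\ne\emptyset$.
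\end{lemma}
\begin{proof}
We may assume that $G$ is weakly connected. Let $L_0$ be the set of vertices reachable from a vertex $v_0$. For odd (resp., even) $i>0$, let $L_i$ consist of the remaining vertices that reach (resp., are reachable from) $L_{<i}$. No edge enters $L_{\le i}$ for odd $i$, and none leaves it for even $i$. Thus a directed path whose least layer is $L_i$ stays in $L_i\cup L_{i+1}$.

Join each vertex of $L_i$ to $L_{<i}$, or to $v_0$ if $i=0$, by the shortest path in the defining direction. Ignoring directions, we get a spanning tree. For each $i$, contract $L_{<i}$ in $G[L_{\le i+1}]$ to a root; for $i=0$, attach a new root to $v_0$. A tree path from the root, with the root omitted, consists of at most two shortest paths of $G$.

Let $H$ be induced by the non-root vertices, and apply Theorem~\ref{thm:sep} with weight one on these vertices. Output $(H,P)$ for each of the at most six resulting shortest paths. Contract them into the root, and recurse on each remaining component together with the root. The depth is $O(\log n)$, and $\pi$ stays in one component until a removed path meets it.
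\end{proof}

We now fix a pair $(H,P)$ with $P=(p_1,\ldots,p_m)$, and keep only the weak component of $H$ that contains $P$. We embed $H$ and modify it as follows. Every edge may also be traversed backwards at cost $n$. Every $p_x$ gets a pendant neighbor at cost zero in both directions, which represents $p_x$ in $U$ and $V$. All other vertices represent themselves. Finally, $P$ is prolonged to new vertices $p_0$ and $p_{m+1}$ by edges of cost $n$ in both directions. Let $d$ be the distance in the modified graph. Then $d\ge\min(d_G,n)$, and shortest paths of $G$ inside $H$ remain the unique shortest paths.

Cut the graph open along the prolonged path. Its edges are duplicated, and each $p_x$ with $1\le x\le m$ splits into copies $p_x^{\rm L}$ and $p_x^{\rm R}$. The result $H^\circ$ is strongly connected, and it has a new face bounded by the two copies of the path. For sides $\sigma,\tau\in\{{\rm L},{\rm R}\}$ and $0\le\ell\le\lceil\log m\rceil$, we define a gate system on $\{1,\ldots,m\}$ by
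\[
a_u(x)=d_{H^\circ}(u,p_x^\sigma),\qquad K_J(x,z)=d(p_x,p_z),\qquad b_v(z)=d_{H^\circ}(p_z^\tau,v).
\]
The gates are consecutive intervals of length $2^\ell$, the last one possibly shorter. Both families are tame by Lemma~\ref{lem:face}, and $\delta\ge d$.

It remains to attach the line systems. Fix a gate $J$. For a vertex $y$ of $P$, or a copy of it, put
\[
A_u(y)=\min_{x\in J}\bigl(a_u(x)+d(p_x,y)\bigr),\qquad B_v(y)=\min_{z\in J}\bigl(d(y,p_z)+b_v(z)\bigr).
\]
By the triangle inequality,
\begin{equation}\label{eq:route}
A_u(y)+d(y,y')+B_v(y')\ge\delta_J(u,v).
\end{equation}

Suppose that $J$ is the union of two gates $J^-<J^+$ of level $\ell-1$. Let $X^-$ and $X^+$ be the sets of both copies of their vertices. These sets lie on complementary arcs of the new face. We order them in opposite directions around the face, and put $L(x,y)=d_{H^\circ}(x,y)$ for $x\in X^+$ and $y\in X^-$. For $x<x'$ and $y<y'$, the paths from $x$ to $y'$ and from $x'$ to $y$ meet. Exchanging their tails shows that $L$ is Monge.

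Let $H^+$ be obtained from $H^\circ$ by gluing the two copies of each vertex of $J^+$, and define $H^-$ from $J^-$ in the same way. Put
\[
\tilde a_u(y)=d_{H^+}(u,y)\quad(y\in X^-),\qquad \tilde b_v(x)=d_{H^-}(x,v)\quad(x\in X^+).
\]
The set $X^-$ still lies on a face of $H^+$, and $X^+$ on a face of $H^-$, so both families are tame.

Take a shortest path tree out of $u$ in $H^+$. Let $Y_u$ be the set of $y\in X^-$ whose tree path meets $J^+$ and first arrives there by an edge that ends, in $H^\circ$, on side $\sigma$. Symmetrically, take a shortest path tree into $v$ in $H^-$. Let $X_v$ be the set of $x\in X^+$ whose tree path meets $J^-$ and last leaves it from side $\tau$. Both trees are chosen with the tie-breaking rule.

\begin{lemma}\label{lem:interval}
Each of $Y_u$ and $X_v$ is a union of at most two intervals.
\end{lemma}
\begin{proof}
By symmetry we consider $Y_u$. Add to the tree $T$ of $u$ a pendant leaf at each $y\in X^-$, drawn inside the face. Leaves of a plane tree that lie on a common face have the same cyclic order around the tree as around the face.

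Call an edge of $T$ an {\em entry} if it is the first edge on its path from $u$ whose head is in $J^+$. Delete everything below the heads of the entries. The remaining tree $T^\circ$ can be drawn in $H^\circ$. The heads of the entries and the surviving pendant leaves are leaves of $T^\circ$ on the new face. Side $\sigma$ of $J^+$ is an arc of that face, so the entries ending there are cyclically consecutive among these leaves. To get the order of the pendant leaves around $T$, replace each entry by the pendant leaves below it. Hence $Y_u$ is cyclically consecutive in $X^-$.
\end{proof}

We return to Lemma~\ref{lem:trans}.

\begin{proof}[Proof of Lemma~\ref{lem:trans}]
We take the systems above for all $(H,P)$, $\ell$, $\sigma$ and $\tau$. If $\ell=0$, let $w$ be the only vertex of $J$. If $J$ has two halves, let $w$ be the first vertex of $J^+$. In both cases we attach the one-position system with entries $A_u(w)$ and $B_v(w)$, whose value is at least $\delta_J$ by~(\ref{eq:route}). Other gates get no line system.

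A gate with two halves gets four more systems. To {\em confine} a sequence to an interval $I$ means to add $\Lambda$ times the distance of the position from $I$, for a sufficiently large $\Lambda$ common to the family. This preserves tameness. Indeed, the difference of two added terms has constant increments on each of $O(1)$ intervals, and where these are nonzero they dictate the sign.

Let $I_u$ be the first interval of $Y_u$ for all $u$, or the second for all $u$. Choose intervals $I_v$ of $X_v$ in the same way. This gives four cases, and in each we omit the vertices that lack the chosen interval. For $x\in I_v$, let $y_v(x)\in X^-$ be the copy at which the tree path from $x$ first reaches $J^-$. Splitting the tree paths at their first and last glued vertices gives
\begin{align}
\tilde a_u(y)&\ge\min_{x\in X^+}\bigl(A_u(x)+L(x,y)\bigr)&&(y\in I_u),\label{eq:a}\\
\tilde b_v(x)&\ge L(x,y_v(x))+B_v(y_v(x))&&(x\in I_v).\label{eq:b}
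\end{align}
We move $\tilde b_v$ from $X^+$ to $X^-$ by setting
\[
\hat b_v(y)=\max_{x\in I_v}\bigl(\tilde b_v(x)-L(x,y)\bigr).
\]
This family is tame by Lemma~\ref{lem:vd}, applied to the sequences $-\tilde b_v$ confined to $I_v$. Let $I'_v$ be the smallest interval containing $y_v(I_v)$. We attach the system formed by $\tilde a_u$ confined to $I_u$ and $\hat b_v$ confined to $I'_v$.

We check that its value is at least $\delta_J$. Only positions $y\in I_u\cap I'_v$ matter. Let $x$ attain the minimum in~(\ref{eq:a}). If $x\in I_v$, let $x_0=x$. If $x$ lies before $I_v$, choose $x_0\in I_v$ with $y_v(x_0)\le y$. If $x$ lies after $I_v$, choose $x_0\in I_v$ with $y_v(x_0)\ge y$. Write $y_0=y_v(x_0)$. In each case the Monge property gives $L(x,y)+L(x_0,y_0)\ge L(x,y_0)+L(x_0,y)$. By (\ref{eq:a}), (\ref{eq:b}) and~(\ref{eq:route}),
\begin{align*}
\tilde a_u(y)+\hat b_v(y)&\ge A_u(x)+L(x,y)+L(x_0,y_0)+B_v(y_0)-L(x_0,y)\\
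&\ge A_u(x)+L(x,y_0)+B_v(y_0)\ \ge\ \delta_J(u,v).
\end{align*}

Now let $\pi$ be the shortest path from $u$ to $v$ in $G$. Take $(H,P)$ from Lemma~\ref{lem:thorup}, and extend $\pi$ to the representatives of $u$ and $v$. Let $\sigma$ be the side from which it first reaches $P$, and $\tau$ the side from which it last leaves $P$. Let $\ell$ be least such that one gate $J$ holds all its visits to $P$. Since $\delta(u,v)\ge d(u,v)=d_G(u,v)$, it suffices to find a system attached to $J$ with value at most $d_G(u,v)$.

If $\pi$ passes through $w$, the one-position system has this property. Otherwise $\ell>0$ and $\pi$ meets both halves of $J$. It cannot visit $J^+$ after $J^-$, because it would follow the shortest path $P$ between those visits and pass through $w$. So let $x\in X^+$ be the copy from which $\pi$ last leaves $J^+$, and let $y\in X^-$ be the copy at which it then reaches $J^-$.

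The prefix of $\pi$ up to $y$ is a path in $H^+$, and the suffix from $x$ is a path in $H^-$. By uniqueness, the corresponding tree paths project onto this prefix and this suffix. Thus $y\in Y_u$, $x\in X_v$ and $y=y_v(x)$. In one of the four systems we therefore have $y\in I_u\cap I'_v$. The triangle inequality in $H^-$ gives $\hat b_v(y)\le d_{H^-}(y,v)$. Hence $\tilde a_u(y)+\hat b_v(y)$ is at most the length of $\pi$.
\end{proof}

\subsection{Hub Cover}\label{sec:cover}
In this subsection, all index sets and sets of positions have size $n^{O(1)}$.

\begin{definition}
Consider a gate system with $\delta\ge0$. A {\em $D$-cover} is a set of hubs such that $h(u,v)\ge\min(\delta(u,v),D)$ whenever $h$ contains $(u,v)$, and every served pair with $\delta(u,v)\le D$ has a hub with $h(u,v)=\delta(u,v)$.
\end{definition}

\begin{lemma}\label{lem:cover}
For every constant $\eps>0$ and $1\le D\le n$, a gate system with $\delta\ge0$ has a $D$-cover of total size $O(n^{\eps}\sqrt D\,(|U|+|V|))$.
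\end{lemma}

We first prove Lemmas~\ref{lem:clip} to~\ref{lem:floor}. The first shows that when $U$ is divided among several bands, the turns of $V$ can be shared among the bands without duplication. This is where the square root comes from.

\begin{lemma}\label{lem:clip}
Let $c_0\preceq c_1\preceq\cdots\preceq c_k$. To every sequence $b$ we can assign sequences $b^{(1)},\ldots,b^{(k)}$ such that:
\begin{enumerate}
\item $b^{(i)}\le b$ pointwise, and $-b^{(i)}\in[c_{i-1},c_i]$;
\item $\min(a+b^{(i)})=\min(a+b)$ for every $a\in[c_{i-1},c_i]$;
\item $\sum_i\turn(b^{(i)}-\bar b^{(i)})\le\turn(b-\bar b)$ for all sequences $b,\bar b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put
\[
m_i(x,y)=\max_{j\in\{i-1,i\}}\bigl(c_j(y)-c_j(x)\bigr),\qquad b^{(i)}(x)=\min_y\bigl(m_i(x,y)+b(y)\bigr).
\]
The function $m_i$ vanishes for $x=y$ and satisfies the triangle inequality. A sequence $a$ lies in $[c_{i-1},c_i]$ exactly when $a(y)-a(x)\le m_i(x,y)$ for all $x,y$. Taking $y=x$ gives $b^{(i)}\le b$, and the triangle inequality gives $b^{(i)}(x)-b^{(i)}(y)\le m_i(x,y)$. This proves 1. Statement 2 follows from $b^{(i)}\le b$ and $a(x)+m_i(x,y)+b(y)\ge a(y)+b(y)$.

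List the rows $m_i(x,\cdot)$ by decreasing $i$, and for equal $i$ by increasing $x$. The increment of such a row at $y$ is that of $c_{i-1}$ if $y\le x$, and that of $c_i$ otherwise. These increments never grow along the list, so the rows form a Monge matrix. Statement 3 follows from Lemma~\ref{lem:vd} and (T2).
\end{proof}

A {\em chain} of groups of sequences is a list of groups in which $\varphi\preceq\psi$ whenever the group of $\varphi$ precedes that of $\psi$.

\begin{lemma}\label{lem:group}
Let $q,s\ge1$ be integers. A family of at most $qs$ sequences with at most $s^2/4$ incomparable pairs can be divided into at most $q+1$ groups of size at most $s$, arranged in at most three chains.
\end{lemma}
\begin{proof}
At most $s$ members are incomparable with $s/2$ or more others. They form a chain with one group. Sort the remaining members by their total increase, and cut the list into groups of size $s$, the last one possibly smaller. For comparable members, the list order agrees with $\preceq$. If a whole group lies between $\varphi$ and $\psi$, then one of its $s$ members is comparable with both, so $\varphi\preceq\psi$. Thus the odd groups form a chain, and so do the even groups.
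\end{proof}

\begin{lemma}\label{lem:cut}
Let $\eta\ge0$ be an integer and let $\mu\ge2$. Consider a line system with value $\delta$ in which all $a_u$ lie in one band of width at most $\mu(\eta+1)$. There are hubs $h$ of total size $(|U|+|V|)\sqrt\mu\,2^{O(\sqrt{\log\mu})}$, each with an interval $W_h$ of positions, such that:
\begin{enumerate}
\item for every pair $(u,v)$ and position $x$, some $h$ contains $(u,v)$ and has $x\in W_h$;
\item if $h$ contains $(u,v)$, then $\delta(u,v)-\eta\le h(u,v)\le\min_{x\in W_h}(a_u(x)+b_v(x))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $q=2^{\lceil\sqrt{\log\mu}\rceil}$, let $k$ be least with $q^{2k}\ge\mu$, and let $N$ be the least power of $q$ with $N\ge|U|+|V|$. Then $k=O(\sqrt{\log\mu})$ and $\sqrt\mu\le q^k\le q\sqrt\mu$. If $N\le q^k$, we give each pair its own hub of value $\delta(u,v)$, with all positions as its interval. Assume $N>q^k$.

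We maintain a collection of {\em parts}. A part has an interval $W$, subsets $U'\subseteq U$ and $V'\subseteq V$, its own versions of $a_u$ and $b_v$ on $W$, and a band that contains all its $a_u$ and $-b_v$. We keep three invariants.
\begin{itemize}
\item Every triple $(u,v,x)$ belongs to some part.
\item The sequences of a part are pointwise at most the original ones.
\item In each part, $\min_W(a_u+b_v)\ge\delta(u,v)$.
\end{itemize}
Lemma~\ref{lem:clip} with a single band gives the initial part. Let $T$ be the number of parts. Let $Z$ be the sum, over all parts, of $\turn(a_u-a_{u'})$ over pairs in $U'$ and $\turn(b_v-b_{v'})$ over pairs in $V'$. Initially $T=1$ and $Z=O(N^2)$.

Suppose that every part has $|U'|\le qs$. We reduce this bound to $s$ as follows. Cut the interval of each part, from left to right, into maximal intervals on which at most $s^2/4$ pairs of the $a_u$ are incomparable. Each interval except the last, when extended by one position, carries more than $s^2/4$ turns. By (T2) we obtain at most $T+4Z/s^2$ intervals in total.

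On each interval, apply Lemma~\ref{lem:group}. For each chain, subdivide the band as $c_0\preceq c_1\preceq\cdots$ so that the $i$th group lies in $[c_{i-1},c_i]$. For an inner boundary $c_i$, we may take as increments the pointwise maximum increments of the $i$th group. That group and the sequences $b_v^{(i)}$ for $v\in V'$ form a new part. Lemma~\ref{lem:clip} preserves the invariants.

There are now at most $(q+1)(T+4Z/s^2)$ parts. The total width at most triples, since there are three chains. The turns on the $U$ side do not increase, and those on the $V$ side at most triple by (T2) and Lemma~\ref{lem:clip}. The definition of a part is symmetric under negating its band, so the same operation is available for $V'$.

In round $j=1,\ldots,k$ we perform both operations with $s=s_j=N/q^j$. Write $T_j$ and $Z_j$ for the values after round $j$. Then $Z_j=O(9^jN^2)$ and $T_j\le(q+1)^2(T_{j-1}+16Z_{j-1}/s_j^2)$. Consequently
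\[
T_js_j^2\le4\,T_{j-1}s_{j-1}^2+O(q^29^jN^2),
\]
and $T_k=O(9^kq^{2k+2})$. The total width is at most $9^k\mu(\eta+1)$.

Finally, cut each part into maximal intervals on which its band has width at most $\eta$. This gives at most $T_k+9^k\mu$ intervals. For each one, with first position $x_0$, make a hub on $U'\times V'$ with $f(u)=a_u(x_0)$ and $g(v)=b_v(x_0)-\eta$, using the sequences of the part. Since $a_u$ and $-b_v$ lie in the band, $a_u+b_v$ stays within $\eta$ of its value at $x_0$. The invariants now give statements 1 and 2. The total size is at most $2s_k(T_k+9^k\mu)=O(9^kq^3N\sqrt\mu)$.
\end{proof}

Directed distances need not lie in a narrow band. The next lemma will produce such bands. A {\em box} is a pair $(W,U')$, where $W$ is a union of consecutive gates and $\emptyset\ne U'\subseteq U$.

\begin{lemma}\label{lem:floor}
Let $(\varphi_u)_{u\in U}$ be sequences whose pairwise differences change sign $O(1)$ times, ignoring zeros. For every constant $\beta>0$ there are boxes such that:
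\begin{enumerate}
\item for every $u$ and every gate $J$, some box has $u\in U'$ and $J\subseteq W$;
\item each gate lies in $O(1)$ boxes, and $\sum|U'|=O(n^\beta|U|)$;
\item each box with more than one gate has an index $u_0\in U$ with $\varphi_{u_0}\le\varphi_u$ on $W$ for all $u\in U'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $s=n^{\beta/2}$. For $u_0\in U$ and an interval $W$, let $C(u_0,W)$ be the set of $u$ with $\varphi_u<\varphi_{u_0}$ somewhere in $W$. Choose a nonempty set $R\subseteq U$ of size $O(s\log n)$ that meets every such set with more than $|U|/s$ elements.

Label each position $x$ by the $u\in R$ that minimizes $(\varphi_u(x),\varphi_u(x-1),\ldots)$ lexicographically, with remaining ties broken by index. Two members change order $O(1)$ times. By \cite{Sz}, the labels form $O(s\log^2n)$ runs.

For each gate $J$ that is not inside one run, output $(J,U)$. There are fewer such gates than runs. The gates inside a run with label $u_0$ form an interval $W$. The set $C=C(u_0,W)$ misses $R$, so $|C|\le|U|/s$. Output $(W,U\setminus C)$, and recurse on $W$ and $C$ if $C\ne\emptyset$.

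The depth is $O(1)$, and a gate lies in at most one box per depth. The index sets at depth $i$ have total size $|U|\cdot O(\log^2n)^i$, and each is used for $O(s\log^2n)$ boxes. This gives statement 2. The other two hold by construction.
\end{proof}

We return to Lemma~\ref{lem:cover}. Each stage of its proof treats a few gates exactly, approximates the others by single positions, and continues with a smaller threshold.

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Assume $\eps\le1$, and put $\gamma=\eps/7$, $\beta=\gamma^2$ and $r=\lceil n^\gamma\rceil$. We argue under the following hypothesis. Whenever an attached line system is restricted to subsets of its indices and shifted by constants so that its value is nonnegative, it has a $D'$-cover of size $O(n^\gamma\sqrt{D'})$ per index, for all $1\le D'\le n$. The hypothesis is trivial for one-position systems, which are single hubs. So the argument first proves the lemma for line systems and every $\eps$. That establishes the hypothesis in general, and a second use of the argument proves the lemma.

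The construction is recursive in $D$. For $D=0$, one hub with $f=g=0$ is a cover. Let $D\ge1$ and $\eta=\lfloor D/(2r)\rfloor$.

\smallskip\noindent{\it Step 1: narrow bands.}
Apply Lemma~\ref{lem:floor} to $(a_u)$. In each box with several gates, put
\[
a'_u=\min(a_u,\ a_{u_0}+D).
\]
This family is tame, because each $a'_u$ switches between its two expressions $O(1)$ times. Inside the box, apply Lemma~\ref{lem:floor} to the increments of the $a'_u$. Inside each resulting box with several gates, apply it once more to their negatives. We use the exponent $\beta/3$ each time, so the final boxes satisfy statements 1 and 2 with exponent $\beta$. Each final box $(W,U')$ with several gates has indices $u^-,u^+$ with
\[
a'_{u^-}\preceq a'_u\preceq a'_{u^+}\quad\text{on $W$, for all }u\in U'.
\]
This band has width at most $2D$, since both boundaries lie pointwise between $a_{u_0}$ and $a_{u_0}+D$. We construct boxes for $V$ in the same way.

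\smallskip\noindent{\it Step 2: pairing the boxes.}
For a $U$-box $(W,U')$, let $V'$ be the union of the index sets of all $V$-boxes whose first gate lies in $W$. Call $(W,U',V')$ a {\em block}, and form blocks from the $V$-boxes symmetrically. Of two intersecting intervals, one contains the first gate of the other. Hence every triple $(u,v,J)$ lies in a block. Each gate lies in $O(1)$ boxes, so the blocks have total size $\sum(|U'|+|V'|)=O(n^\beta(|U|+|V|))$. By symmetry, we describe only a block that comes from a $U$-box.

\smallskip\noindent{\it Step 3: heavy gates.}
A gate of the block is {\em heavy} if it is the only gate, or if the band has width greater than $\eta$ on it. There are at most $4r$ heavy gates, as $2D/(\eta+1)\le4r$. For each of them, restrict its attached line systems to $U'$ and $V'$ and output their $D$-covers. These systems have value at least $\delta$, so their hubs satisfy $h\ge\min(\delta,D)$. Every pair of the block that is served at a heavy gate and has $\delta\le D$ receives an exact hub.

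\smallskip\noindent{\it Step 4: light gates.}
Call the other gates {\em light}. Define $\delta'_J$ as $\delta_J$ with $a'$ in place of $a$. Then $\delta'_J(u,v)=\min(\delta_J(u,v),\delta_J(u_0,v)+D)$. Since $\delta\ge0$,
\begin{equation}\label{eq:cap}
\min(\delta,D)\le\delta'_J\le\delta_J.
\end{equation}
Take the light gates as positions, and put
\[
a^*_u(J)=(a'_u-a'_{u^-})(\min J),\qquad b^*_v(J)=\delta'_J(u^-,v).
\]
The family $(a^*_u)$ is tame and lies in a band of width at most $2D$. The difference $b^*_v(J)-b^*_{v'}(J)$ lies between the minimum and maximum of $b_v-b_{v'}$ on $J$, so $(b^*_v)$ is tame by (T1). On a light gate, $a'_u-a'_{u^-}$ is nondecreasing and rises by at most $\eta$. Therefore
\begin{equation}\label{eq:light}
a^*_u(J)+b^*_v(J)\le\delta'_J(u,v)\le a^*_u(J)+b^*_v(J)+\eta.
\end{equation}
Apply Lemma~\ref{lem:cut} to $(a^*_u)$ and $(b^*_v)$ with $\mu=4r$. By (\ref{eq:cap}) and~(\ref{eq:light}), each resulting hub $h$ satisfies, on all its pairs,
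\begin{equation}\label{eq:shift}
\min(\delta,D)-2\eta\le h\le\min_{J\in W_h}\delta_J.
\end{equation}

For each such $h$, restrict the gate system to $U_h$, $V_h$ and the gates in $W_h$. Subtract $f(u)$ from the uncapped sequence $a_u$ and $g(v)$ from $b_v$, and do the same in the attached systems. The tameness constants are unchanged. The new value $\delta^h=\min_{J\in W_h}\delta_J-h$ is nonnegative by~(\ref{eq:shift}). Compute a $2\eta$-cover recursively, and output $h+h'$ on $U_{h'}\times V_{h'}$ for each of its hubs $h'$. By~(\ref{eq:shift}),
\[
h+h'\ge\min(h+\delta^h,\ h+2\eta)\ge\min(\delta,D).
\]
Suppose that a pair of the block is served at a light gate $J$ and has $\delta\le D$. Some $h$ contains it and has $J\in W_h$. In the new system the pair is still served at $J$, and its value is $\delta-h\le2\eta$. It therefore receives an exact hub. The output is thus a $D$-cover.

\smallskip\noindent{\it Size.}
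Let $N=|U|+|V|$ for the initial system. The threshold at depth $i$ is at most $D/r^i$. So the recursion ends by depth $t=\lfloor\log_rD\rfloor+1\le1/\gamma+1$. One stage multiplies the total number of indices by $O(n^{2\beta}\sqrt r)$, so this number is $O(n^{4\gamma}r^{i/2}N)$ at depth $i$. The final hubs contribute $O(n^{4\gamma}\sqrt{rD}\,N)$. By the hypothesis, the heavy gates at depth $i$ contribute
\[
O\bigl(n^{4\gamma}r^{i/2}N\cdot n^\beta r\cdot n^\gamma\sqrt{D/r^i}\,\bigr)=O(n^{7\gamma}\sqrt D\,N).
\]
Summing over the $O(1)$ depths proves the lemma.
\end{proof}

For labels we need a bound for each vertex. The {\em load} of an index is the number of hubs to which it belongs.

\begin{lemma}\label{lem:load}
The cover in Lemma~\ref{lem:cover} can be chosen with all loads $O(n^{\eps}\sqrt D)$.
\end{lemma}
\begin{proof}
Let $\lambda=O(n^{\eps/2}\sqrt D)$ be the size per index given by Lemma~\ref{lem:cover} with exponent $\eps/2$. For nonempty $U'\subseteq U$ and $V'\subseteq V$, apply that lemma to $|V'|$ copies of each $u\in U'$ and $|U'|$ copies of each $v\in V'$. Keep the least loaded copy of each index. This covers $U'\times V'$ with average load at most $2\lambda$ on each side.

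Fix $V'$ and start with $U'=U$. Keep in the cover only the indices of $U'$ with load at most $4\lambda$, and repeat on the others. Each repetition removes at least half of $U'$. We obtain a cover of $U\times V'$ with maximum load $4\lambda$ on $U$ and average load $O(\lambda\log n)$ on $V'$.

Now start with $V'=V$. Keep only the indices of $V'$ with at most twice the average load, and repeat on the others. After $O(\log n)$ repetitions, all pairs are covered and all loads are $O(\lambda\log n)$.
\end{proof}

\section{Apply the Hub Covers to Compression and Labeling}

\begin{proof}[Proof of Theorem~\ref{thm:hubs}]
Apply Lemma~\ref{lem:load}, with exponent $\eps/2$, to every system of Lemma~\ref{lem:trans}. Add a hub of value zero for each pair $(u,u)$. Every hub satisfies $h\ge\min(d_G,D)$, and every pair at distance less than $D$ has an exact hub.

Discard the hubs that contain no pair. In each other hub, shift $f$ and $g$ by opposite constants so that $\min f=0$. Then $g\ge0$. Delete the members whose value is at least $D$.

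We must still exclude the pairs with $f(u)+g(v)\ge D$. Write numbers in $[0,D]$ with a fixed number of bits. We have $f(u)<D-g(v)$ exactly when, for some string $z$, the number $f(u)$ begins with $z0$ and $D-g(v)$ begins with $z1$. Replace the hub by one hub for each $z$, consisting of those $u$ and $v$. Every remaining pair has $\min(d_G,D)\le h<D$, and hence $h\ge d_G$. No exact value below $D$ is lost. Each vertex belongs to $O(n^{\eps/2}\sqrt D\log^3n)$ hubs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $D\ge2$, choose a set $S$ of $O((n/D)\log n)$ vertices that meets the interior of every shortest path with exactly $D$ edges. Take the hubs of Theorem~\ref{thm:hubs} with exponent $\eps/2$.

(a) Let $D=\max(2,\lceil n/k\rceil)$, and let $Q$ consist of $S$ and the terminals. Then $|Q|=O(k\log n)$. Build a graph on $Q$ and the hubs that meet $Q$. It has an edge $(u,h)$ of length $f(u)$ for $u\in U_h\cap Q$, and an edge $(h,v)$ of length $g(v)$ for $v\in V_h\cap Q$. No distance within $Q$ is underestimated. A shortest path of $G$ between terminals splits at the vertices of $S$ into pieces with fewer than $D$ edges, and each piece has an exact hub. So the terminal distances are preserved. The graph has $O(n^{\eps/2}\sqrt{kn}\log n)$ edges, each described by $O(\log n)$ bits.

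(b) Let $D=\lceil n^{2/3}\rceil$. For each $w\in S$ add a hub with $f(u)=d_G(u,w)$ and $g(v)=d_G(w,v)$, wherever these are finite. The label of a vertex lists its hubs and its values in them. This takes $O((n^{\eps/2}\sqrt D+|S|)\log n)=O(n^{1/3+\eps})$ bits. The distance $d_G(u,v)$ is the minimum of $h(u,v)$ over the hubs that contain $(u,v)$, and it is $\infty$ if there is none.

The constructions use shortest path computations, sorting, minimization and greedy hitting sets, on polynomially many objects of polynomial size. They therefore run in polynomial time.
\end{proof}

\section{Conclusion}
We have compressed the distances among $k$ vertices of an unweighted directed planar graph to $O(n^{\eps}\sqrt{kn})$ bits, and labeled all its vertices with $O(n^{1/3+\eps})$ bits. In particular, encoding an arbitrary $k\times k$ Boolean matrix in the distances among $2k$ terminals requires $k^{3-o(1)}$ vertices even when edges are directed. This answers the question of \cite{AGMW}. We do not know whether the factor $n^{\eps}$ can be made polylogarithmic for directed graphs. Another question is whether the bounds hold on surfaces of higher genus. Section~\ref{sec:cover} applies to any gate system, so it would be enough to extend Lemma~\ref{lem:trans} to such graphs.

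\end{document}
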